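\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\supp}{supp}

\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\lv}{\lvert}
\newcommand{\rv}{\rvert}
\newcommand{\lV}{\lVert}
\newcommand{\rV}{\rVert}

\newcommand{\mA}{\mathcal{A}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mX}{\mathcal{X}}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}

\newcommand{\oX}{\overline{X}}
\newcommand{\dcr}{d^c_{\mathrm{CR}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

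\title[The CR Paneitz Operator and Complete K\"ahler Fillings]{The CR Paneitz Operator and Complete K\"ahler Fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the CR Paneitz operator of a strictly pseudoconvex three-dimensional CR manifold, which need not be compact or embeddable, is nonnegative on compactly supported functions if and only if the manifold bounds a complex surface carrying a complete K\"ahler metric. In that case its null directions are CR pluriharmonic; in every other case it has infinite Morse index. As an application, we show that a hypersurface in $\mathbb{C}^2$ has nonnegative CR Paneitz operator exactly when it bounds a Stein surface, and exactly when each of its relatively compact pieces lies in a closed embeddable CR manifold.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

The purpose of this paper is to determine which three-dimensional CR manifolds have nonnegative CR Paneitz operator. We assume neither compactness, nor completeness, nor embeddability.

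Our conventions are those of~\cite{Lee1988}. Thus $(M^3,J,\theta)$ is a smooth strictly pseudoconvex pseudohermitian manifold without boundary, $T$ is its Reeb vector field, and $Z_1$ is a local frame of $T_{1,0}$ for which $d\theta=i\theta^1\wedge\theta^{\bar1}$. We write $R$ for the Webster curvature and $A_{11}$ for the torsion. Inner products $\lp\cdot,\cdot\rp$ and norms $\lV\cdot\rV$ on $M$ are those of $L^2(\theta\wedge d\theta)$. Let $E^{1,0}$ be the line bundle spanned by $\theta^1$. For a function $\varphi$ and a section $\sigma=\sigma_1\theta^1$ of $E^{1,0}$, set
\[ \partial_b\varphi=\varphi_1\theta^1, \qquad \delta_b\sigma=\sigma_{1,\bar1} , \]
so that $-\delta_b$ is the formal adjoint of $\partial_b$. Covariant derivatives commute according to
\begin{equation}
\label{eqn:commutators}
\varphi_{1\bar1}-\varphi_{\bar11}=i\varphi_0, \quad \varphi_{01}-\varphi_{10}=A_{11}\varphi_{\bar1}, \quad \sigma_{1,1\bar1}-\sigma_{1,\bar11}=i\sigma_{1,0}+R\sigma_1 .
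\end{equation}

The space $\mP$ of CR pluriharmonic functions consists of the real functions annihilated by
\[ P_3\varphi=\left(\varphi_{\bar111}+iA_{11}\varphi_{\bar1}\right)\theta^1 ; \]
see~\cite{Lee1988}. The CR Paneitz operator of Graham and Lee~\cite{GrahamLee1988} is $P_4=\delta_bP_3$. It is real and formally self-adjoint, and the form $\lp P_4\varphi,\varphi\rp$ on $C_c^\infty(M)$ does not depend on the choice of $\theta$~\cite{Hirachi1993}.

\begin{defn}
We write $P_4\geq0$ if $\lp P_4\varphi,\varphi\rp\geq0$ for all $\varphi\in C_c^\infty(M)$. The \emph{index} of an open set $U\subset M$ is the supremum of the dimensions of the subspaces of $C_c^\infty(U)$ on which this form is negative definite.
\end{defn}

Earlier work on the sign of $P_4$ concerns closed manifolds. Chanillo, Chiu and Yang~\cite{ChanilloChiuYang2012} proved that a closed manifold with $P_4\geq0$ and $R>0$ is embeddable. Case, Chanillo and Yang~\cite{CaseChanilloYang2016}, building on~\cite{ChanilloChiuYang2013}, showed that the two properties $P_4\geq0$ and $\ker P_4=\mP$ persist along a real analytic family of closed embedded manifolds, provided that the Webster curvature is uniformly positive, the Szeg{\H o} projectors are continuous, and the CR pluriharmonic functions are stable. Takeuchi~\cite{Takeuchi2020} then established both properties for every closed embeddable manifold. In the opposite direction, the index is infinite for the Rossi spheres~\cite{Takeuchi2024} and for many non-embeddable tori~\cite{HoTakeuchi2026}, although on a closed manifold $P_4$ is always bounded below~\cite{Takeuchi2026}. See~\cite{Takeuchi2025} for a survey.

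For noncompact manifolds, embeddability is not the relevant condition: we will see that a hypersurface embedded in $\bC^2$ can have infinite index. The relevant condition is the following one. Here and below $d^c=\frac{i}{2}(\bar\partial-\partial)$.

\begin{defn}
A \emph{filling} of $M$ is a smooth four-manifold $\oX$ with boundary $M$, together with an integrable almost complex structure, smooth up to the boundary, which induces $J$ on $M$ and for which $M$ is strictly pseudoconvex. The last condition means that $d^c\rho\rv_M$ is a positive multiple of $\theta$ whenever $\rho$ is a defining function that is negative in the interior $X$. The filling is \emph{complete K\"ahler} if $X$ admits a complete K\"ahler metric, and it is \emph{Stein} if $X$ is Stein.
\end{defn}

We do not require $\oX$ to be compact, and we impose no condition on the curvature of the metric or on its behavior near $M$. Our main result is the following.

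\begin{thm}
\label{thm:main}
For any pseudohermitian manifold $(M^3,J,\theta)$, the following are equivalent.
\begin{enumerate}
\item $P_4\geq0$.
\item Every relatively compact open subset of $M$ has finite index.
\item $M$ has a complete K\"ahler filling.
\end{enumerate}
Suppose that these conditions hold, and let $\oX$ be any complete K\"ahler filling. If $u\in C^\infty(M;\bR)$ is the locally uniform limit of a uniformly bounded sequence $u_k\in C_c^\infty(M;\bR)$ with $\lp P_4u_k,u_k\rp\to0$, then $u\in\mP$, and $u$ is the boundary value of a bounded pluriharmonic function on $X$. In particular, every compactly supported real function in $\ker P_4$ is CR pluriharmonic.
\end{thm}

Thus the index of a CR three-manifold is either zero or infinite. The proof also shows that if $P_4\geq0$, then $M$ admits an injective CR immersion into $\bC\bP^4$.

\begin{remark}
\label{rk:closed}
A closed embeddable manifold bounds a strictly pseudoconvex domain in a projective surface~\cite[Theorem~8.1]{Lempert1995}. If $\omega$ is a K\"ahler form on that surface and $\rho$ is a defining function, then $C\omega-dd^c\log(-\rho)$ is a complete K\"ahler metric on the domain for large $C$. Hence Theorem~\ref{thm:main} contains the results of~\cite{CaseChanilloYang2016,Takeuchi2020} quoted above. It also applies, for instance, to the boundary at infinity of the quotient of the ball by an arbitrary torsion-free discrete subgroup of $\mathrm{PU}(2,1)$.

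In the noncompact case, a statement about the kernel needs some condition at infinity. On the Heisenberg group, $\Real(z^2\bar z)$ is annihilated by $P_4$ but not by $P_3$.
\end{remark}

Condition (1) is plainly preserved by limits and by increasing unions. Theorem~\ref{thm:main} transfers this to condition (3), with no uniformity assumption on the fillings.

\begin{cor}
\label{cor:limit}
Let $U_1\subset U_2\subset\dotsb$ be open sets with union $M$, and let $(J^n,\theta^n)$ be pseudohermitian structures on $U_n$ which converge to $(J,\theta)$ in $C^\infty$ on compact sets. If every $(U_n,J^n)$ has a complete K\"ahler filling, then so does $(M,J)$.
\end{cor}

For hypersurfaces in $\bC^2$ we can say more. In this setting the closed embeddable manifolds account for all examples with $P_4\geq0$.

\begin{thm}
\label{thm:c2}
If $M$ admits a CR immersion into $\bC^2$, then the following are equivalent.
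\begin{enumerate}
\item $P_4\geq0$.
\item $M$ has a Stein filling.
\item Every relatively compact open subset of $M$ is CR equivalent to an open subset of a closed embeddable strictly pseudoconvex CR manifold.
\end{enumerate}
\end{thm}

We do not know whether (1) implies (3) in Theorem~\ref{thm:c2} when no immersion into $\bC^2$ is given. In general our argument produces CR sections of the canonical bundle, rather than CR functions.

As an application we treat tubes over plane curves. Compact quotients of tubes over closed curves are among the tori studied in~\cite{HoTakeuchi2026}.

\begin{cor}
\label{cor:tube}
Let $\gamma\subset\bR^2$ be a connected embedded smooth curve with nowhere vanishing curvature, and let $M=\gamma+i\bR^2\subset\bC^2$. If $\gamma$ lies in the boundary of its convex hull, then $P_4\geq0$. Otherwise, for example when $\gamma$ is a logarithmic spiral, $M$ has infinite index.
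\end{cor}

\section{The proof of Theorem~\ref{thm:main}}
\label{sec:main}

The proof has three parts. First we show that a complete K\"ahler filling forces $P_4\geq0$, and we prove the assertion about null directions. Next we show that a manifold of finite index has many global closed sections of its canonical bundle. Finally, we obtain a filling as the maximal analytic continuation of these sections, and we construct a complete K\"ahler metric on it.

The first part rests on the idea, due to Takeuchi~\cite{Takeuchi2020}, of integrating $dd^ch\wedge dd^ch$ for a harmonic extension $h$. He works with an asymptotically complex hyperbolic metric on a compact filling. We can use an arbitrary metric because the additional boundary term has a favorable sign.

For a real function $u$ on $M$, set
\[ \dcr u=\frac{i}{2}\left(u_{\bar1}\theta^{\bar1}-u_1\theta^1\right)-\frac12\left(u_{1\bar1}+u_{\bar11}\right)\theta . \]
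It is shown in~\cite[Sections~3 and~4]{Takeuchi2020} that $d\dcr u=2\Real(\theta\wedge P_3u)$, and that integration by parts then gives, for compactly supported $u$,
\begin{equation}
\label{eqn:takeuchi}
\int_M\dcr u\wedge d\dcr u=-\lp P_4u,u\rp .
\end{equation}

\begin{lem}
\label{lem:harmonic}
Let $(X,\omega)$ be a complete K\"ahler surface, and let $Y\subset X$ be a closed subset which is a smooth four-manifold with strictly pseudoconvex boundary $N$. For each $u\in C_c^\infty(N;\bR)$ there is a harmonic function $h\in C^\infty(Y)$ such that $h\rv_N=u$, $\lv h\rv\leq\sup\lv u\rv$, and
\begin{equation}
\label{eqn:energy}
\int_Y\lv dd^ch\rv^2\,dV_\omega\leq\lp P_4^Nu,u\rp .
\end{equation}
\end{lem}

\begin{proof}
Take a minimizing sequence for the Dirichlet integral among the compactly supported Lipschitz functions on $Y$ which equal $u$ on $N$. After truncation, we may assume that it is bounded by $\sup\lv u\rv$. A subsequence converges weakly in $H^1_{\mathrm{loc}}(Y)$ to a weakly harmonic function $h$ with trace $u$, with $\lv h\rv\leq\sup\lv u\rv$, and with $dh\in L^2$. By elliptic regularity, $h$ is smooth up to $N$. The real $(1,1)$-form $\alpha=dd^ch$ satisfies $\alpha\wedge\omega=0$. It is therefore anti-self-dual, and $\alpha\wedge\alpha=-\lv\alpha\rv^2dV_\omega$.

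Let $\theta$ be a positive contact form on $N$. Then $\theta\wedge d\theta$ defines the boundary orientation. The one-forms $\beta=d^ch\rv_N$ and $\dcr u$ agree on $\ker\theta$, so $\beta=\dcr u+\lambda\theta$ for a real function $\lambda$. Since $\theta\wedge d\dcr u=0$, we have
\[ \beta\wedge d\beta=\dcr u\wedge d\dcr u+\lambda^2\,\theta\wedge d\theta-d\left(\dcr u\wedge\lambda\theta\right) . \]
The first and last terms on the right are supported in $\supp u$. Hence, if $\kappa\in C_c^\infty(X;[0,1])$ equals one near $\supp u$, then~\eqref{eqn:takeuchi} gives
\[ \int_N\kappa^2\beta\wedge d\beta=-\lp P_4^Nu,u\rp+\int_N\kappa^2\lambda^2\,\theta\wedge d\theta\geq-\lp P_4^Nu,u\rp . \]
Applying Stokes' theorem to $\kappa^2d^ch\wedge\alpha$, we obtain
\begin{align*}
\lV\kappa\alpha\rV_{L^2(Y)}^2 & = -\int_N\kappa^2\beta\wedge d\beta+2\int_Y\kappa\,d\kappa\wedge d^ch\wedge\alpha \\
& \leq\lp P_4^Nu,u\rp+C\sup\lv d\kappa\rv\,\lV dh\rV_{L^2(Y)}\lV\kappa\alpha\rV_{L^2(Y)}
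\end{align*}
with an absolute constant $C$. By completeness, there is a sequence of such cutoffs which eventually equal one on each compact set and satisfy $\sup\lv d\kappa\rv\to0$. Along this sequence $\lV\kappa\alpha\rV_{L^2(Y)}$ stays bounded, and~\eqref{eqn:energy} follows in the limit.
\end{proof}

We apply Lemma~\ref{lem:harmonic} after pushing a compact part of $M$ into the filling.

\begin{prop}
\label{prop:sufficient}
If $M$ has a complete K\"ahler filling $\oX$, then $P_4\geq0$ and the final assertion of Theorem~\ref{thm:main} holds.
\end{prop}

\begin{proof}
Fix a collar $M\times(-1,0]\subset\oX$, with coordinates $(x,t)$. Given $u\in C_c^\infty(M;\bR)$, choose $\chi\in C_c^\infty(M;[0,1])$ equal to one near $\supp u$. For small $\varepsilon>0$ set
\[ Y_{\chi,\varepsilon}=X\setminus\left\{(x,t)\colon t>-\varepsilon\chi(x)\right\} . \]
This is a closed subset of $X$ with smooth boundary
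\[ N_{\chi,\varepsilon}=\left\{(x,-\varepsilon\chi(x))\colon\chi(x)>0\right\} . \]
As $\varepsilon\to0$, the graphs of $-\varepsilon\chi$ converge smoothly to $M$ over a neighborhood of the compact set $\supp\chi$. Thus $N_{\chi,\varepsilon}$ is strictly pseudoconvex for small $\varepsilon$. Regarding $u$ as a function on $N_{\chi,\varepsilon}$, we also have
\begin{equation}
\label{eqn:shift}
\lp P_4^{N_{\chi,\varepsilon}}u,u\rp\to\lp P_4u,u\rp .
\end{equation}
The left side is nonnegative by Lemma~\ref{lem:harmonic}. Since $P_4$ is real and symmetric, it follows that $P_4\geq0$.

Now let $u_k\to u$ be as in Theorem~\ref{thm:main}, with $\lv u_k\rv\leq C_0$. Choose cutoffs $\chi_k$ as above for $u_k$, so that they eventually equal one on each compact subset of $M$. Then choose $\varepsilon_k\to0$ so small that each compact subset of $X$ eventually lies in the interior of $Y_k=Y_{\chi_k,\varepsilon_k}$, and so that the two sides of~\eqref{eqn:shift} for $u_k$ differ by at most $1/k$. Lemma~\ref{lem:harmonic} gives harmonic functions $h_k$ on $Y_k$ with $\lv h_k\rv\leq C_0$ and $\lV dd^ch_k\rV_{L^2(Y_k)}\to0$. A subsequence converges smoothly on compact subsets of $X$ to a bounded pluriharmonic function $h$.

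To identify the boundary values of $h$, fix $p\in M$. On a small compact neighborhood $W$ of $p$ in $\oX$ there is a smooth plurisubharmonic function $\psi$ with $\psi(p)=0$ and $\psi<0$ elsewhere. Indeed, one may subtract a small multiple of the squared coordinate distance to $p$ from a strictly plurisubharmonic local defining function. Given $\delta>0$, there is an $A>0$ such that, for all large $k$,
\[ \lv h_k-u(p)\rv\leq\delta-A\psi \]
on the boundary of the compact set $W\cap Y_k$. Near $p$ this holds because $u_k\to u$ locally uniformly, and away from $p$ it holds because $-A\psi\geq2C_0$. Since $\psi$ is subharmonic for every K\"ahler metric, the maximum principle extends the inequality to all of $W\cap Y_k$. Letting $k\to\infty$, we see that $h$ extends continuously to $\oX$ with boundary value $u$.

Finally, over a relatively compact open subset of $M$ and for small $t<0$, the function $h(\cdot,t)$ is annihilated by the operator $P_3$ of the hypersurface $M\times\{t\}$. As $t\to0$ these operators converge smoothly, and $h(\cdot,t)\to u$ uniformly. Hence $P_3u=0$.
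\end{proof}

We turn to the converse. Let
\[ \mA=\left\{\eta\in C^\infty(M;E^{1,0})\colon\delta_b\eta=0\right\} , \]
which is a Fr\'echet space in the topology of smooth convergence on compact sets. The map $\eta\mapsto\eta\wedge\theta$ identifies $\mA$ with the space of closed sections of the canonical bundle; see~\cite{Jacobowitz1987} for the role of such sections in embedding problems. Since
\[ \delta_b(f\eta)=f\delta_b\eta+f_{\bar1}\eta_1 , \]
the quotient of two elements of $\mA$ is a CR function wherever it is defined.

Our source of elements of $\mA$ is the following estimate. It starts from the Bochner formula of Chanillo, Chiu and Yang~\cite{ChanilloChiuYang2012}. The curvature term may be unbounded and of either sign, so we replace it by a locally finite family of linear functionals.

\begin{lem}
\label{lem:estimate}
Suppose that $M$ has finite index. There is an at most countable family $e_j\in C_c^\infty(M;E^{1,0})$, with locally finite supports, such that
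\begin{equation}
\label{eqn:estimate}
\lV\sigma\rV^2\leq3\lV\delta_b\sigma\rV^2+\sum_j\lv\lp\sigma,e_j\rp\rv^2
\end{equation}
whenever $\sigma=\partial_b\varphi$ with $\varphi\in C_c^\infty(M)$.
\end{lem}

\begin{proof}
Using the three identities~\eqref{eqn:commutators} in turn, we find that
\[ (P_3\varphi)_1=\sigma_{1,\bar11}-i\sigma_{1,0}=2\sigma_{1,\bar11}-\sigma_{1,1\bar1}+R\sigma_1 . \]
Since $\lp P_4\varphi,\varphi\rp=-\lp P_3\varphi,\sigma\rp$, integration by parts gives
\begin{equation}
\label{eqn:bochner}
\lp P_4\varphi,\varphi\rp=2\lV\sigma_{1,\bar1}\rV^2-\lV\sigma_{1,1}\rV^2-\int_MR\lv\sigma\rv^2 .
\end{equation}

Choose a negative definite subspace of $C_c^\infty(M)$ of maximal dimension, and a basis $\varphi^1,\dotsc,\varphi^m$ of it with $\lp P_4\varphi^j,\varphi^k\rp=-\delta^{jk}$. By maximality, the form is nonnegative on the orthogonal complement of this subspace with respect to the form. Therefore
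\[ \lp P_4\varphi,\varphi\rp\geq-\sum_{j=1}^m\lv\lp\varphi,P_4\varphi^j\rp\rv^2=-\sum_{j=1}^m\lv\lp\sigma,e_j\rp\rv^2, \qquad e_j:=P_3\varphi^j . \]
Write $\lv\nabla_b\sigma\rv^2=\lv\sigma_{1,1}\rv^2+\lv\sigma_{1,\bar1}\rv^2$. Combining the last inequality with~\eqref{eqn:bochner} yields
\begin{equation}
\label{eqn:first}
\lV\nabla_b\sigma\rV^2+2\lV\sigma\rV^2\leq3\lV\delta_b\sigma\rV^2+\int_M(2+\lv R\rv)\lv\sigma\rv^2+\sum_{j=1}^m\lv\lp\sigma,e_j\rp\rv^2 .
\end{equation}

Next, let $K\subset V$ with $K$ compact and $V$ open and relatively compact in $M$. Let $\varepsilon>0$, and let $f_1,f_2,\dotsc\in C_c^\infty(V;E^{1,0})$ be dense in $L^2(V;E^{1,0})$. We claim that, for some $n$, every smooth section $\tau$ of $E^{1,0}$ satisfies
\begin{equation}
\label{eqn:rellich}
\int_K(2+\lv R\rv)\lv\tau\rv^2\leq\varepsilon\int_V\left(\lv\nabla_b\tau\rv^2+\lv\tau\rv^2\right)+n\sum_{l\leq n}\lv\lp\tau,f_l\rp\rv^2 .
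\end{equation}
If not, there are sections $\tau_n$ for which the left side equals one and the right side is less than one. They are bounded in the Folland--Stein space $S^{1,2}(V)$, and they converge weakly to zero in $L^2(V)$. Restriction from $S^{1,2}(V)$ to $L^2(K)$ is compact, because $S^{1,2}\subset H^{1/2}_{\mathrm{loc}}$~\cite{FollandStein1974}. Hence $\tau_n\to0$ in $L^2(K)$, which is a contradiction.

Cover $M$ by compact sets $K_k\subset V_k$, $k\geq1$, where the $V_k$ form a locally finite family of relatively compact open sets. Summing~\eqref{eqn:rellich} with $\varepsilon=2^{-k}$, we obtain a locally finite family $(e_j)_{j>m}$ such that
\[ \int_M(2+\lv R\rv)\lv\sigma\rv^2\leq\lV\nabla_b\sigma\rV^2+\lV\sigma\rV^2+\sum_{j>m}\lv\lp\sigma,e_j\rp\rv^2 . \]
Inserting this into~\eqref{eqn:first} proves~\eqref{eqn:estimate}.
\end{proof}

We also need a regularity statement which goes back to Kohn~\cite{Kohn1985}. It is local, and it does not require closed range.

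\begin{lem}
\label{lem:regularity}
If $v\in L^2(M)$ and $\delta_b\partial_bv$ is smooth, then $\partial_bv$ is smooth. If $v_n\to0$ in $L^2(M)$ and $\delta_b\partial_bv_n\to0$ in $C^\infty$, then $\partial_bv_n\to0$ in $C^\infty$.
\end{lem}

\begin{proof}
On any closed pseudohermitian three-manifold, embeddable or not, there are Heisenberg pseudodifferential operators $G$ and $S$ such that $G\delta_b\partial_b+S-I$ and $\partial_bS$ are smoothing. This is the complex conjugate of~\cite[Proposition~25.4 and Corollaries~25.64 and~25.67]{BealsGreiner1988}; see the statement in~\cite[Section~4]{Takeuchi2024}. Thus $\partial_b-\partial_bG\,\delta_b\partial_b$ is smoothing, and $\partial_bG$ is pseudolocal.

By Darboux's theorem, a neighborhood of any $p\in M$ can be identified with an open subset of $S^3$ with its standard contact form. After shrinking it, $J$ extends to a compatible CR structure on $S^3$. Applying the preceding paragraph to $\chi v$, where $\chi$ is a cutoff equal to one near $p$, proves the first claim. The second follows from the closed graph theorem, applied to $\partial_b$ on the Fr\'echet space $\{v\in L^2(M)\colon\delta_b\partial_bv\in C^\infty(M)\}$.
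\end{proof}

\begin{lem}
\label{lem:approximation}
Suppose that $M$ has finite index. Let $g_n\in C_c^\infty(M;E^{1,0})$ satisfy $\lV g_n\rV\to0$ and $\delta_bg_n\to0$ in $C^\infty$. Then there are $\eta_n\in\mA$ such that $\eta_n-g_n\to0$ in $C^\infty$.
\end{lem}

\begin{proof}
Let $g\in C_c^\infty(M;E^{1,0})$. By~\eqref{eqn:estimate}, the functional
\[ \bigl(-\delta_b\sigma,(\lp\sigma,e_j\rp)_j\bigr)\longmapsto\lp\sigma,g\rp, \qquad \sigma\in\partial_bC_c^\infty(M), \]
is well defined on a subspace of $L^2(M)\oplus\ell^2$, and its norm is at most $\sqrt3\lV g\rV$. By the Riesz representation theorem, there are $v\in L^2(M)$ and $(c_j)\in\ell^2$ with $\lV v\rV^2+\sum\lv c_j\rv^2\leq3\lV g\rV^2$ such that the distribution
\[ \eta=g-\partial_bv-\sum_jc_je_j \]
is orthogonal to $\partial_bC_c^\infty(M)$. In other words, $\delta_b\eta=0$. The sum is locally finite, so $\delta_b\partial_bv=\delta_b(g-\sum c_je_j)$ is smooth. Lemma~\ref{lem:regularity} now shows that $\eta\in\mA$.

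Apply this construction to $g=g_n$. Then $v\to0$ in $L^2$ and $\sum c_je_j\to0$ in $C^\infty$, whence $\delta_b\partial_bv\to0$ in $C^\infty$. By Lemma~\ref{lem:regularity}, $\partial_bv\to0$ in $C^\infty$.
\end{proof}

We apply Lemma~\ref{lem:approximation} to approximate peak sections, which we construct as in Boutet de Monvel's embedding theorem~\cite{BoutetDeMonvel1975}. The third conclusion below will prevent our filling from continuing across $M$.

\begin{lem}
\label{lem:peak}
Suppose that $M$ has finite index, and let $p\in M$.
\begin{enumerate}
\item In any local frame, the map $\eta\mapsto(\eta_1,Z_1\eta_1,T\eta_1)(p)$ sends $\mA$ onto $\bC^3$.
\item If $p'\neq p$, then evaluation sends $\mA$ onto $E^{1,0}_p\oplus E^{1,0}_{p'}$.
\item Let $\eta^0\in\mA$ be nonzero at $p$, and let $z$ be a CR embedding of a neighborhood of $p$ into $\bC^2$. For each ball $B$ centered at $z(p)$ there is an $\eta\in\mA$ such that $\eta/\eta^0$ does not agree to infinite order at $p$ with $F\circ z$ for any $F\in\mO(B)$.
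\end{enumerate}
\end{lem}

\begin{proof}
An equation $Z_{\bar1}f+af=0$ can be solved in formal power series at $p$, with arbitrary data on a hypersurface to which $Z_{\bar1}$ is not tangent. By Borel's lemma, there are smooth functions $f^1,f^2$ and a smooth section $\zeta$ of $E^{1,0}$ near $p$ such that $Z_{\bar1}f^1$, $Z_{\bar1}f^2$ and $\delta_b\zeta$ vanish to infinite order at $p$, and such that at $p$
\[ f^1=f^2=0, \qquad df^1=\theta^1, \qquad df^2=\theta, \qquad \zeta_1=1 . \]
The map $(f^1,f^2)$ embeds a neighborhood of $p$ as a hypersurface in $\bC^2$. The induced CR structure agrees with $J$ to infinite order at $p$, so this hypersurface is strictly pseudoconvex at the origin. The Levi polynomial of a strictly plurisubharmonic defining function then gives a polynomial $\phi$ in $f^1,f^2$ such that
\[ \phi(p)=0, \qquad T\phi(p)\neq0, \qquad \Real\phi\leq-c\lv x\rv^2 \]
near $p$, where $c>0$ and $x$ denotes local coordinates centered at $p$.

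Let $\chi$ be a cutoff with small support which equals one near $p$. For $q\in\{1,f^1,f^2\}$ set
\[ g^q_n=\chi\,q\,e^{n\phi}\zeta . \]
Then $\lV g_n^q\rV\to0$ by dominated convergence. Moreover, $\delta_bg_n^q=(a+nb)e^{n\phi}$, where $a$ and $b$ are smooth, supported in $\supp\chi$, and vanish to infinite order at $p$. Its derivatives of order $k$ are therefore bounded by
\[ C_{k,l}\,n^{k+1}\lv x\rv^{2l}e^{-cn\lv x\rv^2}\leq C_{k,l}'\,n^{k+1-l} \]
for every $l$. By Lemma~\ref{lem:approximation}, there are $\eta_n^q\in\mA$ with $\eta_n^q-g_n^q\to0$ in $C^\infty$.

The image of the map in (1) is a subspace of $\bC^3$, and hence is closed. Taking $q=f^1$ and $q=f^2$ shows that it contains $(0,1,0)$ and $(0,0,1)$. Taking $q=1$ shows that it contains a vector with nonzero first entry. This proves (1). In the same way, if $p'\notin\supp\chi$, then the image in (2) contains $(\zeta(p),0)$. Interchanging $p$ and $p'$ proves (2).

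Suppose that (3) fails for some $B$. The Cauchy estimates on a fixed smaller ball give constants $C_k>0$, independent of $\eta$, such that
\[ \sup_k C_k^{-1}\left\lv T^k(\eta/\eta^0)(p)\right\rv<\infty \]
for each $\eta\in\mA$. By the uniform boundedness principle, there are a compact set $K$ and constants $m$ and $C$ such that
\[ \left\lv T^k(\eta/\eta^0)(p)\right\rv\leq C\,C_k\lV\eta\rV_{C^m(K)} \]
for all $k$ and all $\eta\in\mA$. Take $k=m+1$ and $\eta=\eta_n^q$ with $q=1$. The right side is $O(n^m)$, while the left side is asymptotic to a positive multiple of $n^{m+1}$. This is a contradiction.
\end{proof}

\begin{lem}
\label{lem:immersion}
Suppose that $M$ has finite index. There are $\eta^0,\dotsc,\eta^4\in\mA$, with no common zero, such that $[\eta^0:\dotsb:\eta^4]$ is an injective CR immersion of $M$ into $\bC\bP^4$.
\end{lem}

\begin{proof}
It suffices to find five sections whose jets, in the sense of Lemma~\ref{lem:peak}(1), span $\bC^3$ at each point, and whose values span $E^{1,0}_p\oplus E^{1,0}_{p'}$ whenever $p\neq p'$. Indeed, the first condition says that near each point two of the quotients have differentials which are linearly independent over $\bC$. These differentials span the same space as $\theta$ and $\theta^1$, so the two quotients define a local CR embedding into $\bC^2$. The second condition gives injectivity.

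Let $K$ be a compact subset of $M$, or of the complement of the diagonal in $M\times M$. The tuples which satisfy the relevant condition on $K$ form an open subset of $\mA^5$. By Lemma~\ref{lem:peak} and compactness, there is a finite-dimensional subspace $\mA_0\subset\mA$ on which the relevant evaluation map is surjective at all points near $K$. The $3\times5$ complex matrices of rank less than three have real codimension $6>\dim M$. The $2\times5$ complex matrices of rank less than two have real codimension $8>2\dim M$. By Sard's theorem, adding almost any element of $\mA_0^5$ to a given tuple produces one which satisfies the condition on $K$. Thus our open set is dense. Baire's theorem, applied to countably many $K$, completes the proof.
\end{proof}

We now construct the surface which will fill $M$. Fix $N\geq4$. Consider pairs $(\Sigma,s)$, where $\Sigma\subset\bC\bP^N$ is a locally closed two-dimensional complex submanifold and $s=(s_\eta)_{\eta\in\mA}$ is a family of holomorphic sections of $\mO(1)\rv_\Sigma$, indexed by the set $\mA$. Two pairs define the same germ at a point if they coincide on a neighborhood of that point. Let $\mX$ be the set of all germs. We use the natural maps $\Sigma\to\mX$ as charts. By the identity theorem, $\mX$ is Hausdorff. Thus each of its components is a complex surface, and the base point map $\iota\colon\mX\to\bC\bP^N$ is a holomorphic immersion.

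Choose homogeneous coordinates $\xi_0,\dotsc,\xi_N$, and split the affine coordinates on $\{\xi_0\neq0\}$ as $(z,w)\in\bC^2\times\bC^{N-2}$. Let $\mX_z\subset\mX$ be the open set of germs over this affine chart for which $\Sigma$ is a graph $w=w(z)$. The map $z\colon\mX_z\to\bC^2$ identifies $\mX_z$ with the space of germs of families $\bigl(w,(s_\eta/\xi_0)_{\eta\in\mA}\bigr)$ of holomorphic functions with a common domain in $\bC^2$. Each component of $\mX_z$ is therefore the domain of existence of a family of holomorphic functions.

We use the following classical theorems of Cartan--Thullen and Oka; see~\cite[Chapters~1 and~2]{JarnickiPflug2000}. The domain of existence of a family of holomorphic functions is pseudoconvex. A Riemann domain over $\bC^2$ is pseudoconvex if and only if it is locally pseudoconvex at each boundary point, if and only if $-\log$ of its boundary distance is plurisubharmonic, and if and only if it is Stein. In particular,
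\begin{equation}
\label{eqn:stein}
\text{every component of $\mX_z$ is Stein.}
\end{equation}

Stein manifolds carry complete K\"ahler metrics~\cite{Grauert1956}. However, $\mX$ is only a union of the sets $\mX_z$, and each projection $z$ may ramify on $\mX$. To obtain a complete metric, we glue the boundary distances of finitely many projections by the patching technique of~\cite{Demailly1992,Richberg1968}.

\begin{prop}
\label{prop:complete}
Every component $X$ of $\mX$ admits a complete K\"ahler metric.
\end{prop}

\begin{proof}
Let $\bF$ be the bundle of complex two-planes in $T\bC\bP^N$, which is a compact K\"ahler manifold. Assigning to a germ its tangent plane defines a holomorphic immersion $\nu\colon X\to\bF$. Let $\omega_0$ be the pullback of a K\"ahler form on $\bF$.

A choice of $(z,w)$ as above gives a chart $(z,w,a)$ of $\bF$, where $a$ is the slope $dw/dz$ of the plane. The preimage of this chart under $\nu$ is $X\cap\mX_z$. Every point of $\bF$ is the origin of such a chart. Hence there are finitely many charts $(z^j,w^j,a^j)$ such that, with
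\[ \bF_j(r)=\left\{\max\bigl(\lv z^j\rv,\lv w^j\rv,\lv a^j\rv\bigr)<r\right\} , \]
the sets $\bF_j(1)$ cover $\bF$. Put $X_j=\nu^{-1}(\bF_j(3))$. It is a sublevel set of a continuous plurisubharmonic function on $X\cap\mX_{z^j}$, so by~\eqref{eqn:stein} it is pseudoconvex. For $y\in X_j$, let $r_j(y)\in(0,3]$ be the supremum of the radii $r$ such that $z^j$ maps some neighborhood of $y$ in $X_j$ biholomorphically onto the ball $B(z^j(y),r)$. Then $-\log r_j$ is continuous and plurisubharmonic on $X_j$.

We claim that there is a constant $L\geq1$ such that
\begin{equation}
\label{eqn:comparable}
r_j\leq Lr_k \quad\text{on } \nu^{-1}\bigl(\bF_j(2)\cap\bF_k(2)\bigr)
\end{equation}
for all $j$ and $k$. Let $y$ lie in this set, put $r=r_j(y)$, and let $b\colon B(z^j(y),r)\to X_j$ be the local inverse of $z^j$ through $y$. The components of $\nu\circ b$ in the $j$-th chart are bounded by $3$. By the Cauchy estimates, on $B(z^j(y),\varepsilon r)$ they differ from their values at the center by at most $C\varepsilon$, for $\varepsilon\leq1/2$. The derivative of $z^k\circ b$ has the form $H\circ\nu\circ b$, where $H$ is a fixed continuous function from the overlap of the two charts to $\mathrm{GL}(2,\bC)$. Also, $\bF_j(2)\cap\bF_k(2)$ is relatively compact in $\bF_j(3)\cap\bF_k(3)$. We may therefore choose $\varepsilon$, independently of $y$, so that $b$ maps $B(z^j(y),\varepsilon r)$ into $X_k$, and so that on this ball
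\[ \left\lV d(z^k\circ b)-H(\nu(y))\right\rV\leq\tfrac12\left\lV H(\nu(y))^{-1}\right\rV^{-1} . \]
Then $z^k\circ b$ is injective on this ball. Its image contains $B(z^k(y),c\varepsilon r)$, where $c>0$ is independent of $y$. This proves~\eqref{eqn:comparable}.

Choose smooth functions $\psi_j\leq0$ on $\bF$ which vanish on $\bF_j(1)$ and equal $-1-\log L$ outside a compact subset of $\bF_j(2)$. Define
\[ \Phi_0(y)=\max\left\{-\log r_j(y)+\psi_j(\nu(y))\colon\nu(y)\in\bF_j(2)\right\} . \]
If $\nu(y)\in\bF_j(2)$ is close to the boundary of $\bF_j(2)$, and $k$ is such that $\nu(y)\in\bF_k(1)$, then~\eqref{eqn:comparable} shows that the $j$-th entry is smaller than the $k$-th. Thus $\Phi_0$ is locally the maximum of a fixed set of entries. It follows that $\Phi_0$ is continuous and that $dd^c\Phi_0\geq-C\omega_0$ for a constant $C>0$. Moreover,
\begin{equation}
\label{eqn:lower}
\Phi_0\geq-\log r_j\geq-\log3 \quad\text{on } \nu^{-1}(\bF_j(1)) .
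\end{equation}
Richberg's approximation theorem~\cite{Richberg1968}, in the form for quasi-plurisubharmonic functions given in~\cite{Demailly1992}, provides a smooth function $\Phi$ with $\lv\Phi-(\Phi_0+5)\rv\leq1$ and $dd^c\Phi\geq-(C+1)\omega_0$. In particular $\Phi\geq2$, and
\begin{align*}
\omega & :=(C+2)\omega_0+dd^c(\Phi-\log\Phi) \\
& =(C+2)\omega_0+\left(1-\Phi^{-1}\right)dd^c\Phi+\Phi^{-2}d\Phi\wedge d^c\Phi \\
& \geq\omega_0+d\log\Phi\wedge d^c\log\Phi .
\end{align*}
Thus $\omega$ is a K\"ahler form.

To see that $\omega$ is complete, let $y\colon[0,1)\to X$ be a path of finite $\omega$-length. Then $\Phi\circ y$ is bounded, and $\nu(y(t))$ converges to a point of some $\bF_j(1)$. By~\eqref{eqn:lower}, there is an $r>0$ such that $r_j(y(t))>r$ for all $t$ near $1$. Since $z^j(y(t))$ converges, there is a $t_0$ near $1$ such that $z^j(y(t))\in B(z^j(y(t_0)),r/2)$ for all $t\geq t_0$. By uniqueness of lifts, $y(t)$ is the image of $z^j(y(t))$ under the local inverse of $z^j$ on $B(z^j(y(t_0)),r)$. Hence $y(t)$ converges in $X$.
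\end{proof}

It remains to attach $M$ to $\mX$. We use Lewy's extension theorem~\cite{Lewy1956}; see also~\cite{Boggess1991}. It states that each point of a smooth strictly pseudoconvex hypersurface $V\subset\bC^2$ has a neighborhood $B$, with connected pseudoconvex side $B^+$, such that every smooth CR function on $V$ extends uniquely to a holomorphic function on $B^+$ which is smooth up to $B\cap V$. The set $B$ does not depend on the function.

\begin{prop}
\label{prop:filling}
If $M$ has finite index, then $M$ has a complete K\"ahler filling.
\end{prop}

\begin{proof}
Let $\iota_M=[\eta^0:\dotsb:\eta^N]$ be an injective CR immersion of $M$ into $\bC\bP^N$ by elements of $\mA$ with no common zero, as provided by Lemma~\ref{lem:immersion}. Given $p\in M$, choose the homogeneous coordinates so that $\eta^0(p)\neq0$ and so that $z\circ\iota_M$ embeds a neighborhood $V$ of $p$ into $\bC^2$. We identify $V$ with its image, and take $B\ni p$ as in Lewy's theorem. The CR functions $w\circ\iota_M$ and $\eta/\eta^0$, for $\eta\in\mA$, extend to holomorphic functions $\tilde w$ and $f_\eta$ on $B^+$. The graph of $\tilde w$, together with the sections $s_\eta=f_\eta\xi_0$, defines an open holomorphic embedding
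\[ \jmath\colon B^+\to\mX_z . \]

Let $X$ be the union of those components of $\mX$ which meet the image of some such $\jmath$, and put $\oX=X\sqcup M$. Extend each $\jmath$ to $B^+\cup(B\cap V)$ by the inclusion of $V$ into $M$. We claim that these maps, together with the charts of $X$, make $\oX$ a filling of $M$.

First we check that the charts are compatible. At points of $X$ this is clear. Suppose that two charts $\jmath$ and $\jmath'$, associated with coordinates $z$ and $z'$, contain the point $x\in M$. Near $x$, the map $\Psi=z'\circ\iota\circ\jmath$ is holomorphic on $B^+$ and smooth up to the boundary. It restricts to the CR diffeomorphism between the two images of a neighborhood of $x$ in $M$. Its differential at $x$ is complex linear and maps one real hyperplane onto another, so it is invertible. As $\Psi$ preserves the sign of the Levi form, it is a diffeomorphism between one-sided neighborhoods of $x$ on the pseudoconvex sides. By the uniqueness of the extensions, $\jmath=\jmath'\circ\Psi$ near $x$.

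Next we check that $\oX$ is Hausdorff. The maps $\iota$ and $\iota_M$ together define a continuous map $\oX\to\bC\bP^N$ which is injective on $M$. Thus we need only separate a point $p\in M$ from a point $y\in X$. If this were impossible, there would be a chart $\jmath$ at $p$ and points $z_n\in B^+$ such that $z_n\to p$ and $\jmath(z_n)\to y$. Then $\iota(y)=\iota_M(p)$. The slopes $d\tilde w(z_n)$ are bounded, so $y\in\mX_z$. Hence $y$ is represented by a graph over a ball $B'$ centered at $p$, on which all of the functions $F_\eta=s_\eta/\xi_0$ are holomorphic. For large $n$, the germ $\jmath(z_n)$ is a germ of this representative, so $F_\eta=f_\eta$ near $z_n$ for every $\eta$. Letting $n\to\infty$, we see that $F_\eta$ and $f_\eta$ have the same Taylor series at $p$. This contradicts Lemma~\ref{lem:peak}(3).

Finally, countably many of the charts $\jmath$ cover $M$, and each $B^+$ is connected. By compatibility, $X$ therefore has countably many components. Each of them carries a complete K\"ahler metric by Proposition~\ref{prop:complete}, and in particular is second countable. Thus $\oX$ is a complete K\"ahler filling.
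\end{proof}

We can now prove Theorem~\ref{thm:main}. Clearly (1) implies (2). If (2) holds, then Proposition~\ref{prop:filling} and Proposition~\ref{prop:sufficient}, applied to each relatively compact open set $U\subset M$, show that $P_4\geq0$ on $C_c^\infty(U)$. Hence (1) holds. Proposition~\ref{prop:filling}, applied to $M$ itself, shows that (1) implies (3). Proposition~\ref{prop:sufficient} shows that (3) implies (1), and it gives the final assertion.

Corollary~\ref{cor:limit} follows at once, since for fixed $\varphi\in C_c^\infty(M)$ the number $\lp P_4\varphi,\varphi\rp$ depends continuously on the pseudohermitian structure.

\section{The proof of Theorem~\ref{thm:c2}}
\label{sec:c2}

Stein surfaces carry complete K\"ahler metrics, so (2) implies (1) by Theorem~\ref{thm:main}. By Remark~\ref{rk:closed}, (3) also implies (1).

Suppose that $P_4\geq0$, and let $z=(z_1,z_2)\colon M\to\bC^2$ be a CR immersion. The form $dz_1\wedge dz_2$ is a nowhere vanishing closed section of the canonical bundle, so it corresponds to a nowhere vanishing $\eta^0\in\mA$. In the proof of Proposition~\ref{prop:filling}, take $N=7$ and use the sections $\eta^0$, $z_1\eta^0$, $z_2\eta^0$, followed by the five sections of Lemma~\ref{lem:immersion}. Then all of the charts $\jmath$ may be formed with the single projection $z$. Replacing $X$ by the union of the components of $\mX_z$ which meet their images, we obtain a filling $\oX$ which is Stein by~\eqref{eqn:stein}. This proves (2). Moreover, $z$ extends to a local diffeomorphism $\oX\to\bC^2$ which is holomorphic on $X$.

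To prove (3), let $U\subset M$ be open and relatively compact. Choose a function $\chi\in C_c^\infty(M;[0,1])$ equal to one near $\overline U$. Attach a thin outer collar to $\oX$, and extend $z$ to it as a local diffeomorphism. This realizes $M$ as a two-sided hypersurface in a Riemann domain over $\bC^2$. Near $\supp\chi$, choose a strictly plurisubharmonic defining function $\rho$ for $M$, and use coordinates $(x,\rho)$ with $x\in M$. Fix $\delta>0$ small and $0<\varepsilon<\delta/2$, so that both
\[ \rho-\varepsilon\chi \qquad\text{and}\qquad \rho':=\rho-\delta(1-\chi) \]
are strictly plurisubharmonic near $\supp\chi\times[-\delta,\delta]$. Set
\[ X'=X\cup\left\{(x,\rho)\colon0\leq\rho<\varepsilon\chi(x)\right\} . \]
Near the closure of the added set, $X'$ is bounded by the strictly pseudoconvex hypersurface $\{\rho=\varepsilon\chi\}$. Elsewhere it coincides with $X$. Hence $X'$ is locally pseudoconvex at each of its boundary points, and so it is Stein. Let $\Phi$ be a smooth strictly plurisubharmonic exhaustion function of $X'$.

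In $X'$, the inequality $\rho'>-\delta/2$ can hold only on $\supp\chi\times(-\delta/2,\varepsilon)$. Therefore $\psi=\max(\rho',-\delta/2)$, extended by the constant $-\delta/2$, is a continuous plurisubharmonic function on $X'$. For $A\in\bR$ set
\[ F_A=\widetilde{\max}(\psi,\Phi-A) . \]
Here $\widetilde{\max}$ is a regularized maximum: it is smooth, convex, nondecreasing in each variable, commutes with adding a constant to both variables, and equals the maximum when its arguments differ by at least $\delta/8$.

The zero set of $F_A$ is compact. At each of its points, either $\psi=\rho'$ nearby or $F_A=\Phi-A$ nearby. Thus $F_A$ is smooth and strictly plurisubharmonic near its zero set. At each zero, either $\partial F_A/\partial A\neq0$ or $dF_A=d\rho'\neq0$. By Sard's theorem, zero is a regular value of $F_A$ for almost every $A$. For large $A$ we also have $F_A=\rho$ near $\overline U$. For a suitable $A$, therefore, $\{F_A=0\}$ is a closed strictly pseudoconvex hypersurface in the Stein surface $X'$, and it contains $U$ as an open subset. It is embeddable because $X'$ is Stein. This proves (3).

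\section{The proof of Corollary~\ref{cor:tube}}
\label{sec:tube}

Since the curvature of $\gamma$ does not vanish, $M$ is strictly pseudoconvex, and the convex hull of $\gamma$ has nonempty interior $\Omega$. If $\gamma\subset\partial\Omega$, then $\gamma$ is open in $\partial\Omega$ by invariance of domain. The tube $\Omega+i\bR^2$ is convex, so $(\Omega\cup\gamma)+i\bR^2$ is a Stein filling of $M$. Theorem~\ref{thm:main} gives $P_4\geq0$.

Otherwise there is a point $p\in\gamma\cap\Omega$. The tube theorem for CR functions~\cite{BoivinDwilewicz1998,Kazlow1979} states that every smooth CR function on $M$ extends to a continuous function on $(\Omega\cup\gamma)+i\bR^2$ which is holomorphic on $\Omega+i\bR^2$. Let $\eta^0\in\mA$ correspond to $dz_1\wedge dz_2$. Then all of the functions $\eta/\eta^0$, for $\eta\in\mA$, agree near $p$ with functions holomorphic on one fixed ball centered at $p$. By Lemma~\ref{lem:peak}(3), $M$ cannot have finite index.

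\end{document}
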